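\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\br}{br}
\DeclareMathOperator{\tn}{tn}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\hull}{hull}
\DeclareMathOperator{\cost}{cost}
\newcommand{\X}{\widetilde X}

\title{Bridge and tunnel numbers of alternating links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every link decomposes into two trivial tangles, and the least number of strings needed is its bridge number. Lackenby asked whether the bridge number and the tunnel number of an alternating knot can be detected, or at least estimated, from an alternating diagram. We show that both can be estimated up to a universal constant factor. For a prime alternating link, they are comparable to the number of regions of any reduced alternating diagram from which a simple local rule reaches all the others. So is the rank of the link group. In particular, the bridge number of such a link is at most a constant times the rank of its group.
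\end{abstract}

\maketitle

\section{Overview}

We fix terminology, describe the result, and explain how the paper is arranged.

Throughout, $L$ is a non-trivial, prime, non-split alternating link in $S^3$, $D$ is a reduced alternating diagram of $L$, and $G=\pi_1(S^3-L)$. The \textit{bridge number} $\br(L)$ is the least $n$ for which a sphere cuts $L$ into two trivial $n$-string tangles. The \textit{tunnel number} $\tn(L)$ is the least number of arcs that must be attached to $L$ to make its exterior a handlebody. The \textit{rank} of $G$ is the least size of a generating set. For every link, $\rank G\le \tn(L)+1\le \br(L)$.

Menasco showed that splitting spheres and connected sum spheres can be seen in an alternating diagram, and he described the possible positions of a Conway sphere \cite{Menasco}. Hass, Thompson and Tsvietkova proved that if $L$ decomposes into two prime 2-string tangles, then some such decomposition can be seen in $D$, unless $D$ is a pseudo-Montesinos diagram \cite{HTT}. These results concern essential spheres with few punctures. A bridge sphere compresses to both sides and may have any number of punctures. Lackenby asked whether one can nevertheless detect, or just estimate, the bridge number and the tunnel number from an alternating diagram \cite{LackenbySurvey}.

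Diagrams are known to give upper bounds. Blair, Kjuchukova, Velazquez and Villanueva proved that $\br(L)\le\omega(D)$ \cite{BKVV}. Here the \textit{Wirtinger number} $\omega(D)$ is the least number of strands of $D$ from which all strands can be reached, if the overstrand and one understrand at a crossing give the other understrand. See \cite{Araujo} for a diagrammatic upper bound on tunnel number. Lower bounds are harder. Lackenby classified the alternating knots of tunnel number one \cite{LackenbyTunnel}, and all of them have bridge number at most three. Quotients of $G$ give lower bounds for many particular links, as in \cite{BKM}. We know of no earlier two-sided estimate that covers all alternating diagrams.

Mark some regions of $D$, and apply the following \textit{marking rule} for as long as possible: if three of the four regions at a crossing are marked, mark the fourth. The \textit{seed number} $s(D)$ is the least number of regions from which the rule marks every region. A count of this kind also appears in work of Ito \cite{Ito}. We prove that there is a universal constant $C$ such that
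\[
\rank G\ \le\ \tn(L)+1\ \le\ \br(L)\ \le\ \omega(D)\ \le\ 2s(D)-4\ \le\ C\rank G
\]
(Theorem \ref{Main}). The content is the last inequality. It answers the estimation form of Lackenby's question for both invariants; composite knots are covered by Corollary \ref{Composite}. It also bounds the bridge number of $L$ linearly in its tunnel number, which is impossible for general knots, as torus knots show. Our constant is large, and we do not determine any of these invariants exactly.

The proof has two ingredients. The first is the Dehn complex of $D$, whose non-positive curvature goes back to Weinbaum \cite{Weinbaum}; see \cite{BH,Wise}. We show that a set of regions at which the marking rule is stuck gives, after a cheap enlargement, a uniformly quasiconvex subgroup of $G$. This is in the spirit of the perimeter method of McCammond and Wise \cite{MW}. The second is a Nielsen reduction in the tradition of Weidmann \cite{Weidmann} and Kapovich and Weidmann \cite{KW}. We show that a generating set always has some $j$ members, after Nielsen moves, that can be exchanged for $O(j)$ marked regions. Exchanging many generators at once is what makes the bound linear.

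Section \ref{Dehn} describes the Dehn complex and its flat pieces. In Section \ref{Trivial} we state the main theorem and deduce it from two propositions, which are proved in Sections \ref{Marked} and \ref{Factors}. Section \ref{Braids} applies the theorem to a family of alternating braids.

\section{The Dehn complex and its flats}\label{Dehn}

Let $Q$ be the graph on the projection sphere dual to $D$. Its vertices are the regions of $D$, shaded black and white, and its faces are the crossings. By \cite{Menasco}, $D$ is connected and prime. So $Q$ is a simple bipartite graph, and every face is bounded by a 4-cycle. If $Q$ is the complete bipartite graph $K_{2,n}$, then $L$ is a $(2,n)$-torus link and $s(D)=3$. \textit{We exclude this case in Sections \ref{Dehn}, \ref{Marked} and \ref{Factors}.} Then no 4-cycle bounds two faces, and so no two vertices of degree two are adjacent.

The \textit{Dehn complex} $X$ has a vertex on each side of the projection sphere, an edge through each region, and a square for each crossing. The sides of the square are the four regions at the crossing, in cyclic order. We have $\pi_1X=G$. The corners of a square correspond to the four edges of $D$ at the crossing, with the two under-edges at the upper vertex and the two over-edges at the lower one. Since $D$ alternates, the link of each vertex of $X$ is $Q$. Hence the universal cover $\X$ is a CAT(0) square complex, and $G$ is torsion-free.

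Each edge of $\X$ is \textit{labelled} by a vertex of $Q$, and each square by a face. Orient the edges of $Q$ from black to white. At one vertex of $X$, every edge of $Q$ represents a corner of the face on its left, and at the other vertex, of the face on its right. This gives two rules.

\begin{itemize}
\item[(X1)] Let $u,v,u'$ be a path in $Q$. At any vertex of $\X$, the squares with corners $uv$ and $vu'$ are labelled by faces on opposite sides of this path.
\item[(X2)] Let $pq$ be an edge of $\X$ labelled $v$. If a square containing $pq$ has its other side at $p$ labelled $u$, then its other side at $q$ is labelled by the next neighbor of $v$ after $u$. The direction of rotation about $v$ depends only on $(p,q)$.
\end{itemize}

We use the following standard facts about CAT(0) square complexes \cite{BH,WiseBook}. Hyperplanes dual to black edges are pairwise disjoint, so they are the edges of a tree $T_1$. The white ones give a tree $T_2$. The projections $\pi_i\colon\X\to T_i$ embed $\X$ in $T_1\times T_2$, isometrically on 1-skeleta. The convex subcomplexes are the non-empty intersections of $\X$ with products of subtrees. Nearest point projection to a convex subcomplex is computed in each tree separately. Two convex subcomplexes contain vertices that are separated only by the hyperplanes separating the subcomplexes. Finally, suppose a combinatorial map from a connected square complex to $X$ embeds each vertex link as an induced subgraph of $Q$. Then it is a local isometry, and it lifts to an embedding of the universal cover as a convex subcomplex of $\X$.

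Let $w_i,b_i$, $i\in\mathbb Z$, be the white and black regions beside the successive edges of $D$ along a component of $L$. In the square tiling of the plane, give the vertex $(x,y)$ the \textit{level} $x-y$. Label the horizontal edges between levels $i$ and $i+1$ by $w_i$, and the vertical ones by $b_i$. This defines a local isometry to $X$, and we call its lifts \textit{flats}. For each vertex $p$ of $\X$ and each face $c$ of $Q$, exactly one flat has link $\partial c$ at $p$. The two squares at $p$ along its level are then labelled $c$. The group $G$ permutes the flats, taking levels to levels. The stabilizer of a flat $F$ acts on it by translations, and it contains the translation $\mu_F$ by $(1,1)$, which is a meridian.

A path in $\X$ is \textit{straight} if it does not backtrack and all its edges have one color. Straight paths are geodesics. A straight path is \textit{elementary} if it lies in a flat or carries at most two distinct labels. A \textit{band} along a straight path $\gamma$ is a subcomplex $\gamma\times[0,1]$, and its edges across $[0,1]$ are its \textit{rungs}. Distinct bands along $\gamma$ share no rung.

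\begin{lemma}\label{Three}
A straight path with three distinct bands along it carries at most two labels.
\end{lemma}

\begin{proof}
Let $v,v',v''$ be consecutive labels. The rungs between $v$ and $v'$ are labelled by three common neighbors of $v$ and $v'$, and the resulting paths from $v$ to $v'$ cut the sphere into three disks. By (X2), the three successors of these neighbors around $v'$ are adjacent to $v''$. No one closed disk contains all three successors. So $v''=v$.
\end{proof}

The next lemma is related to Lackenby's analysis of normal squares in \cite{LackenbyVolume}. A vertex of a rectangle is \textit{inner} if it is not on the boundary, and \textit{deep} if it is at distance at least two from the boundary. A row or column of edges is \textit{deep} if it contains a deep vertex.

\begin{lemma}\label{Grid}
Let $R\subset\X$ be a product of geodesics of the two trees, drawn with either color horizontal.
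\begin{enumerate}
\item If $R$ is finite, then either every deep row or every deep column is a concatenation of at most seven elementary paths.
\item If the rows are infinite rays and the columns are finite, then some column is a concatenation of at most seven elementary paths.
\end{enumerate}
\end{lemma}

\begin{proof}
At an inner vertex $p$, the labels $E_p,N_p,W_p,S_p$ of the edges in the four compass directions form a 4-cycle $C_p$ in $Q$. By (X1), the faces labelling the NE and SW squares at $p$ lie on one side of $C_p$, and the NW and SE faces lie on the other. Call $p$ \textit{positive} if $C_p$ bounds the NE and SW face, and \textit{negative} if it bounds the NW and SE face. Call $p$ \textit{horizontal} if each side of $C_p$ has a common neighbor of $E_p$ and $W_p$ in its interior. Define \textit{vertical} in the same way using $N_p$ and $S_p$. By planarity these four types exclude each other. A deep vertex of none of these types is \textit{mixed}. Steps 1--3 may be applied after any rotation or reflection of the picture. Quarter turns and reflections in the axes exchange the two signs.

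\smallskip
\textit{Step 1: horizontal vertices.} Let $p$ and its eastern neighbor $q$ be inner. Suppose neither the NE nor the SE face at $p$ contains both $N_p$ and $S_p$. Then $N_q$ and $S_q$ are interior to opposite sides of $C_p$. Their common neighbor $E_q$ must be $W_p$, and so both $p$ and $q$ are horizontal. The supposition holds whenever $p$ is horizontal. Therefore a row containing a horizontal vertex has all its inner vertices horizontal, and carries only two labels.

\smallskip
\textit{Step 2: signs.} Adjacent vertices of the same sign lie in one flat, together with all their squares. Call an edge between vertices of opposite signs a \textit{switch}. Suppose $r$ is negative and its eastern neighbor $u$ is positive. Both $C_r$ and $C_u$ bound the face $c$ labelling the square below $ru$. So the face $c'\ne c$ labelling the square above $ru$ shares the path $N_r,E_r,S_r$ with $c$, and $E_r$ has degree two.

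Let $r'$ be the vertex above $r$, and suppose it is inner. The NW square at $r$ is labelled $c$, so $W_{r'}=E_r$, and hence $N_{r'}=S_r$. Thus $C_{r'}=\partial c'$ and $r'$ is negative. Likewise the vertex above $u$ is positive. So a switch with signs $(-,+)$ propagates upward through all inner vertices, and one with signs $(+,-)$ propagates downward.

Since every switch has a label of degree two, adjacent sides of a square are never both switches. If all four vertices of a square have signs, the side opposite a switch is therefore a switch.

\smallskip
\textit{Step 3: mixed vertices.} Let $p$ be mixed, with labels $E,N,W,S$. Since $C_p$ bounds no face, a face containing $N,S$ and a face containing $E,W$ cannot lie on the same side of it. Apply Step 1 in all four directions. After a reflection, the NE and SW faces contain $N,S$, and the NW and SE faces contain $E,W$. This description is invariant under a quarter turn.

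Let $v$ be the fourth vertex of the NE face. It is interior to a side of $C_p$ in whose interior $E$ has no neighbor. So the only common neighbors of $v$ and $E$ are $N$ and $S$. Let $r,q,u$ be the vertices north, east and northeast of $p$. The horizontal edges at $r$ are labelled $E$ and $v$, so $r$ is negative. By a quarter turn, $q$ is positive, so its NE square has the same label as the SE square at $p$. It follows that the horizontal edges at $u$ are labelled $v$ and $E$, and $u$ is positive. By Step 2, every inner vertex above $p$ is negative.

By symmetry, the other inner vertices in the row of a mixed vertex all have one sign, and those in its column all have the opposite sign. Two mixed vertices must then lie in different rows and columns, and their rows must have opposite signs. So there are at most two mixed vertices.

\smallskip
\textit{Proof of (1).} Suppose some deep vertex is horizontal. Its row meets every column, so by Steps 1 and 3 no deep vertex is vertical or mixed. By Step 2, a deep row above it has no switch $(+,-)$, and a deep row below it has no switch $(-,+)$. So each deep row either carries two labels, or has signs on all its deep vertices with at most one switch among them. The case of a vertical vertex is symmetric.

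Suppose next that there is a mixed vertex $p$. A row through a mixed vertex is a union of two elementary paths. Consider a horizontal switch between deep vertices, with neither end in the column of a mixed vertex. By Step 2 it propagates to the row of $p$, which has no switch. So each other deep row has at most four switches between deep vertices. It is covered by five elementary paths and its two end edges.

Finally, suppose all deep vertices have signs. Switches between them then propagate in both directions. A line of horizontal switches cannot cross a line of vertical ones, so one of the two kinds is absent.

\smallskip
\textit{Proof of (2).} Suppose no column is as claimed. Then there are at least two deep rows, and no deep vertex is vertical or mixed. We will find an infinite band in which the labels of all squares contain the same two opposite vertices $v,v'$. These faces follow each other around $v$ and $v'$ and fill the sphere, so that $Q=K_{2,n}$, which was excluded.

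If all deep vertices have signs, there is a vertical switch. It propagates to a band whose rungs have labels of degree two, and this band will do. Otherwise some deep row is horizontal, with labels $v,v'$. Consider the band between it and an adjacent deep row. If that row has signs, it has at most one switch. Then the band eventually lies in a flat, so its squares eventually contain $v$ and $v'$. Suppose instead that the adjacent row is horizontal. The rungs run in cyclic order through the common neighbors of $v$ and $v'$, of which there are at least four. As $Q$ contains no $K_{3,3}$, both rows carry the labels $v,v'$, and so does every square between them.
\end{proof}

Call a segment of $T_i$ \textit{light} if it is the projection of a straight path that is a concatenation of at most seven elementary paths. Otherwise call it \textit{heavy}. Points, single edges and subsegments of light segments are light. The \textit{length} $|\sigma|$ of a segment is the largest number of edge-disjoint heavy subsegments. For vertices of $\X$ put
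\[
\rho(x,y)=\big|[\pi_1x,\pi_1y]\big|+\big|[\pi_2x,\pi_2y]\big|.
\]
This is $G$-invariant, and $\rho(x,z)\le\rho(x,y)+\rho(y,z)+2$.

\begin{lemma}\label{Heavy}
Let $\sigma$ be a heavy segment. The hyperplanes that cross every hyperplane of $\sigma$ are the edges of a light segment. No non-trivial element of $G$ preserves $\sigma$.
\end{lemma}

\begin{proof}
Say $\sigma\subset T_1$. Let $P$ be the intersection of the subtrees $\pi_2(h)$, over the hyperplanes $h$ of $\sigma$. Then $\sigma\times P\subset\X$, and the edges of $P$ are the hyperplanes in question. By Lemma \ref{Three}, $P$ has no vertex of valence three or more. By Lemma \ref{Grid}(2) it contains no ray. So it is empty or a segment, and by Lemma \ref{Grid}(1) such a segment is light.

If $g\ne1$ preserves $\sigma$, then $g^2\neq1$ preserves each hyperplane of $\sigma$. Since $G$ acts freely on $\X$, the element $g^2$ has an axis in $T_2$. This axis lies in $P$, which is impossible.
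\end{proof}

\begin{lemma}\label{Cheap}
Any two vertices $x,y$ are joined by a concatenation of at most $c_0(\rho(x,y)+1)$ elementary paths, where $c_0$ is universal.
\end{lemma}

\begin{proof}
A segment of length $n$ is a concatenation of at most $2n+1$ light ones. Cut $[\pi_1x,\pi_1y]$ in this way, and let $\sigma$ be the first piece. The subtrees $\pi_2(h)$, for $h$ in $\sigma$, have a common point, and each meets $[\pi_2x,\pi_2y]$. By the Helly property of subtrees, some straight path over $\sigma$ lies on a geodesic from $x$ to $y$. Continue from its end with the next piece, and then subdivide the white paths in between. We obtain a geodesic made of $O(\rho(x,y)+1)$ straight paths with light projections.

Let $\gamma$ be one of them. It is one side of a possibly degenerate rectangle whose opposite side consists of at most seven elementary paths. By Lemma \ref{Grid}(1), either the ends of $\gamma$, or the ends of each of the two transverse sides, are joined by at most $2+7+2$ elementary paths. This is also clear if a side has at most three edges. So the ends of $\gamma$ are joined by at most $29$ elementary paths.
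\end{proof}

\section{Decomposition into two trivial tangles}\label{Trivial}

We now state the main result.

\begin{theorem}\label{Main}
There is a constant $C$ with the following property. If $D$ is a reduced alternating diagram of a non-trivial prime non-split link $L$ with group $G$, then
\[
\rank G\le \tn(L)+1\le \br(L)\le \omega(D)\le 2s(D)-4\le C\rank G .
\]
\end{theorem}

The proof rests on two propositions. Fix a vertex $o$ of $\X$, and write $\hull$ for the smallest convex subcomplex containing a set.

\begin{proposition}\label{Weight}
There are a universal constant $c$ and a function $\wt$ from the subgroups of $G$ to the non-negative integers, monotone under inclusion, such that:
\begin{itemize}
\item[(W1)] $\wt(G)\ge s(D)$, and some non-trivial subgroup has weight at most $7$;
\item[(W2)] $\wt\langle J,g\rangle\le\wt(J)+c\,(\rho(o,go)+1)$ for all $J\le G$ and $g\in G$;
\item[(W3)] every $J$ lies in a subgroup $\bar J$ of the same weight such that each vertex of $\hull(\bar Jo)$ is within $\rho$-distance $3$ of $\bar Jo$.
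\end{itemize}
\end{proposition}

\begin{proposition}\label{Nielsen}
There is a universal constant $c'$ such that, if $G$ is generated by a non-trivial subgroup $H$ and $k$ further elements, then $\wt(G)\le\wt(H)+c'k$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{Main}]
The propositions give $s(D)\le7+c'\rank G$, and this also holds for the torus diagrams that were excluded. This proves the last inequality. The first two are classical, and the third is the main theorem of \cite{BKVV}.

For the fourth, list the $V$ regions in the order in which they are marked from $s(D)$ seeds. Each region that is not a seed is marked at some crossing. Call its two edges at that crossing \textit{derived}. No edge is derived twice, since a derived edge is assigned to the later of its two regions. As $D$ has $2V-4$ edges, exactly $2s(D)-4$ are not derived. At the crossing where a pair of edges is derived, the other two edges are adjacent and lie between earlier regions. So the strands containing the underived edges give all strands, and $\omega(D)\le2s(D)-4$.
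\end{proof}

The Heegaard genus of the exterior and the least number of meridians generating $G$ both lie between $\rank G$ and $\br(L)$. So we obtain the following.

\begin{corollary}
For non-trivial prime non-split alternating links, the rank, meridional rank, Heegaard genus, tunnel number and bridge number agree up to a universal constant factor.
\end{corollary}

The prime summands of an alternating knot can be read from a reduced alternating diagram \cite{Menasco}, so composite knots are also covered.

\begin{corollary}\label{Composite}
Let $K$ be the connected sum of prime knots $K_1,\dots,K_n$ with reduced alternating diagrams $D_1,\dots,D_n$. Then
\[
\frac1{9C}\sum s(D_i)\le\tn(K)<\br(K)\le2\sum s(D_i).
\]
\end{corollary}

\begin{proof}
We have $\br(K)\le\sum\br(K_i)$. Scharlemann and Schultens proved that $\tn(K)\ge\frac13\sum\tn(K_i)$ for any prime knots $K_i$ \cite[Section 9]{SS}. Since $\tn(K_i)\ge1$ and $s(D_i)\ge3$, Theorem \ref{Main} gives $\tn(K_i)\ge s(D_i)/(3C)$.
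\end{proof}

\section{Marked regions and convex subgroups}\label{Marked}

In this section we prove Proposition \ref{Weight}. Let $A_0$ be the set of four regions at a fixed crossing. All sets $A$ of marked regions will contain $A_0$. Write $Q[A]$ for the subgraph induced by $A$. We call $A$ \textit{closed} if the following hold.

\begin{itemize}
\item[(C1)] No face of $Q$ has exactly three marked vertices.
\item[(C2)] If an unmarked vertex $x$ has more than one marked neighbor, then it has exactly two, $p$ and $q$. Moreover, there is a marked vertex $a$ such that $xpaq$ bounds a disk $\Delta_x$ with no marked interior vertex, and $p$ and $q$ are joined by a path in $Q[A]-a$.
\end{itemize}

For a component $f$ of $S^2-Q[A]$, let $e(f)$ be its total boundary length minus $4\chi(f)$. Since $Q[A]$ contains a cycle, $e(f)$ is even and non-negative. It vanishes exactly when $f$ is a disk bounded by a 4-cycle. If $Q[A]$ has $V$ vertices and $E$ edges, then $\sum e(f)=4V-2E-8$. Define
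\[
\Phi(A)=\sum_f\max(e(f)-1,0)+\mathrm{bl}(A)+3\,\mathrm{comp}(A).
\]
Here $\mathrm{comp}$ counts the components of $Q[A]$, and $\mathrm{bl}$ counts its blocks, that is, its cut edges and maximal 2-connected subgraphs. Let $s(A)$ be the least number of regions from which the marking rule marks all of $A$.

\begin{lemma}\label{Potential}
Marking one more region raises $s(A)+\Phi(A)$ by at most $8$. If $A$ is not closed, some further region can be marked without raising it.
\end{lemma}

\begin{proof}
Mark a vertex $x$ that has $d$ marked neighbors. The component $f$ containing $x$ is replaced by components whose values of $e$ add up to $e(f)+4-2d$. If $d\le1$, then $\Phi$ rises by at most $7$.

Let $d\ge2$. The first term of $\Phi$ does not rise. It drops if $d\ge3$, or if $d=2$ and $f$ is cut into two parts with $e>0$. Suppose the marked neighbors of $x$ lie in $j$ components. If $j\ge2$, then $\mathrm{bl}+3\,\mathrm{comp}$ changes by at most $j+3(1-j)<0$. If $j=1$ it does not rise, and it drops unless the neighbors lie in one block. So $\Phi$ does not rise, and it drops unless $x$ satisfies the conclusion of (C2).

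Finally, $s(A)$ rises by at most one, and not at all if $x$ is the fourth vertex of a face violating (C1).
\end{proof}

Fix an edge $oo'$ of $\X$ with label in $A_0$. Let $O$ be the set of vertices joined to $o$ by paths with marked labels. The elements $g$ with $go\in O$ form a subgroup $H_A$, and $O=H_A\{o,o'\}$.

\begin{lemma}\label{Fibers}
Let $A$ be closed. There is a connected subgraph $Y$ of $\hull(O)$ containing $O$, such that each vertex of $Y$ is in $O$ or adjacent to it, and $Y\cap\pi_1^{-1}(v)$ is connected or empty for every vertex $v$ of $T_1$. If $H_A=G$, then every region is marked.
\end{lemma}

\begin{proof}
We name cells by their labels. A \textit{ladder} is a band of $n\ge2$ squares $c_1,\dots,c_n$ with black rungs $b_0,\dots,b_n$, such that $b_0$ and $b_n$ are the only marked rungs, and one side $w_1\cdots w_n$ is a marked path with vertices in $O$. The other side $w'_1\cdots w'_n$ is its \textit{outer side}. The ends of the outer side lie in $O$, and $w_1'$ and $w_n'$ are unmarked by (C1). A \textit{syllable} is an outer side, or a marked white edge with ends in $O$.

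\smallskip
\textit{Claim 1. A syllable is determined by its first oriented edge.}

By (C2), $w_{i+1}$ is the only marked neighbor of $b_i$ other than $w_i$. So a ladder is determined by its first rung and first outer edge. Suppose two ladders have the same first outer edge $x$ and different first rungs. These rungs are the two marked neighbors of $x$. By (X1), the first square of one of the ladders lies in $\Delta_x$. Its unmarked rung $b_1$ is then interior to $\Delta_x$, and has two marked white neighbors. But $\Delta_x$ contains only one marked white vertex.

\smallskip
\textit{Claim 2. The only band along the outer side of a ladder is the ladder itself.}

Suppose a second band has rungs $\beta_i\ne b_i$. Take $0<i<n$, and let $b_ipaq$ bound the disk $\Delta_i=\Delta_{b_i}$. By (X1), exactly one of $c_i,c_{i+1}$ lies in $\Delta_i$. Reversing the ladder if necessary, we may assume it is $c_{i+1}$.

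Choose the largest interval $j\le i\le l$ for which $c_{j+1},\dots,c_l$ all contain both $p$ and $q$. Since $w_1'$ and $w_n'$ are unmarked, $1\le j$ and $l\le n-1$. For $j\le m\le l$ we have $\{w_m,w_{m+1}\}=\{p,q\}$. Adding or removing these faces one at a time gives disks $\Delta_m$ bounded by $b_mpaq$, with no marked interior vertices and with $\Delta_m=c_{m+1}\cup\Delta_{m+1}$ for $m<l$. By (X1), $\Delta_m$ contains $c_{m+1}$ and not $c_m$. So $w_j'$ lies outside $\Delta_j$, and $w'_{l+1}$ is interior to $\Delta_l$.

The vertex $w_j'$ is unmarked by (C2). If it were adjacent to $a$, the path $a,w_j',b_j$ and an arc across $\Delta_j$ would form a curve separating $p$ from $q$ and meeting $Q[A]$ only at $a$. This contradicts (C2). Hence $\beta_j\notin\Delta_j$.

For $j\le m<l$, rule (X2) says that $b_m\mapsto b_{m+1}$ and $\beta_m\mapsto\beta_{m+1}$ are steps in the same direction around $w'_{m+1}\in\{p,q\}$. Every neighbor of $w'_{m+1}$ in $\Delta_{m+1}$ has its predecessor in $\Delta_m$. By induction, $\beta_l\notin\Delta_l$. But $\beta_l$ is adjacent to the interior vertex $w'_{l+1}$, a contradiction.

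\smallskip
Let $Y$ be the union of all syllables and all marked black edges with ends in $O$. Syllables are geodesics, so $Y\subset\hull(O)$. Join two vertices of $O$ by a concatenation of such pieces with the fewest black edges, in which no syllable is followed by its reverse. We claim that its projection to $T_1$ does not backtrack.

Otherwise two successive black edges are dual to one hyperplane. The white path between them is straight by Claim 1. It therefore runs along that hyperplane, and is a side of a band whose end rungs are the two black edges. Cut this band at its marked rungs. By Claim 2, a piece along an outer side is a ladder, and its other side is marked. Any other piece has a marked side. It is either a ladder or a single square, which is entirely marked by (C1). So the opposite side of the band is a concatenation of syllables, and using it saves two black edges. This proves the claim.

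Thus two vertices of $O$ in one fiber of $\pi_1$ are joined by a straight concatenation of syllables. Every vertex of $Y$ is joined to $O$ by a white path in $Y$, so the fibers of $Y$ are connected.

If $H_A=G$, then $O$ contains every vertex, and every white edge is a straight concatenation of syllables. Outer sides have at least two edges, so every white region is marked. Some black region is marked, and then (C1) shows that all are.
\end{proof}

\begin{lemma}\label{Near}
If $A$ is closed, each vertex $z$ of $\hull(O)$ is within $\rho$-distance $2$ of $O$.
\end{lemma}

\begin{proof}
It suffices to find $y\in Y$ with $\rho(z,y)\le1$. Since $Y$ is connected, there are $y_1,y_2\in Y$ with $\pi_iy_i=\pi_iz$. If $[\pi_2z,\pi_2y_1]$ is light, take $y=y_1$. Otherwise let $\tau=[\pi_2z,u]$ be its shortest heavy initial segment. By Lemma \ref{Fibers}, some path in $Y$ from $y_1$ to $y_2$ projects into $[\pi_1z,\pi_1y_2]$. It contains a vertex $y$ with $\pi_2y=u$.

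Any hyperplane of $[\pi_1z,\pi_1y]$ and any hyperplane of $\tau$ put $z,y,y_1,y_2$ in four different quadrants, so they cross. By Lemma \ref{Heavy}, $[\pi_1z,\pi_1y]$ is light, and $\rho(z,y)=1$.
\end{proof}

A long path in a flat may carry very many labels, so we account for such paths separately. Call a flat $F$ \textit{marked} if it passes through a vertex of $O$ at which its four labels are marked. Then $\mu_F\in H_A$, and hence $F\subset\hull(O)$. Call a vertex of $F$ \textit{bare} if $\hull(O)$ has only four edges there. Let $I(F)$ be the smallest interval of levels that contains $F\cap O$ and all vertices of $F$ that are not bare.

\begin{lemma}\label{Zone}
Let $A$ be closed and $F$ marked. Each vertex of $F$ with level in $I(F)$ is joined to $O$ by a path with at most five distinct labels.
\end{lemma}

\begin{proof}
Let $\gamma$ be nearest point projection to $F$, and let $h$ be a hyperplane disjoint from $F$. Suppose $h$ separates both $y$ and $y'$ from $F$. Then $\gamma(y)$ and $\gamma(y')$ are joined by a straight path in $F$. Its hyperplanes cross $h$, and also cross all hyperplanes of the color of $h$ between $F$ and $h$. So it has a band outside $F$, besides the two in $F$. By Lemma \ref{Three}, it carries at most two labels.

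Let $y\in Y$. If $\pi_1y\in\pi_1F$, then the fiber of $\pi_1$ through $y$ meets $F\cap O$, since this set is $\mu_F$-invariant. That fiber is a tree which $Y$ meets in a subtree, so $\gamma(y)\in Y$. Otherwise let $h$ be the first hyperplane on the arc from $\pi_1F$ to $\pi_1y$. Some edge of $Y$ is dual to $h$. Its two ends have the same image under $\gamma$, and this image lies in $Y$ by the first case. So in both cases $\gamma(y)$ is joined to $O$ by a path with at most three labels.

If $z\in F$ is not bare, an edge of $\hull(O)$ at $z$ is dual to a hyperplane disjoint from $F$. Some $y\in Y$ lies beyond this hyperplane, so $z$ is joined to $\gamma(y)$ by a path in $F$ with at most two labels. These paths and $\gamma(Y)$ form a connected set, which meets every level in $I(F)$. Finally, the powers of $\mu_F$ preserve $O$ and act transitively on each level.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Weight}]
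A \textit{tube} is an element $t\in G$ together with marked flats $F,F'$ such that $tF=F'$. A \textit{state} is a set $A$ together with finitely many tubes. Its \textit{group} $\Gamma$ is generated by $H_A$ and the tubes, and its \textit{weight} is
\[
s(A)+\Phi(A)+88\cdot(\text{number of tubes}).
\]
Tubes remain tubes when $A$ grows. Let $\wt(J)$ be the least weight of a state whose group contains $J$. The state $A_0$ with no tubes has weight $7$ and a non-trivial group.

For (W2), take a state of weight $\wt(J)$ whose group contains $J$, and a path from $o$ to $go$ as in Lemma \ref{Cheap}. We treat its elementary pieces in turn. Suppose a piece runs from $x\in\Gamma\{o,o'\}$ to $y$. After translating by $\Gamma$, we may assume $x\in O$. If the piece has at most two labels, mark them. If it lies in a flat $F$, mark the labels of $F$ at $x$ and at $y$, and write $y=ty_0$ with $y_0\in\{o,o'\}$. Both $t^{-1}F$ and $F$ are now marked, so we may add $t$ as a tube. In either case $y\in\Gamma\{o,o'\}$ for the new state, and by Lemma \ref{Potential} the weight has risen by at most $152$. At the end $g\in\Gamma$, which proves (W2).

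For (W3), consider the states of weight $\wt(J)$ whose group contains $J$. Choose one with the fewest tubes and, subject to that, with $A$ largest. By Lemma \ref{Potential}, $A$ is closed. The \textit{separation} of a tube is the distance between the intervals $tI(F)$ and $I(F')$ of levels of $F'$. If it were at most one, Lemma \ref{Zone} would join $O$ to $tO$ by a path with at most eleven labels. Marking these would put $t$ in $H_A$, and we could delete the tube without raising the weight. So every separation is at least two. Among the states in question, take one with least total separation.

If $F$ is an end of a tube, then $I(F)$ omits some level. So the stabilizer of $F$ in $H_A$ is $\langle\mu_F\rangle$. Each end of a tube lies on one of the two \textit{sides} of its flat, according to where the interval from the other end falls.

We claim that no two ends lie on the same side of the same flat, modulo $H_A$. The two ends of one tube cannot, because a tube from $F$ to itself is a translation. For two different tubes, inverting them and multiplying by elements of $H_A$ gives $t_1F_1=t_2F_2=F$, where $t_1$ has separation no larger than that of $t_2$. Replacing $t_2$ by $t_1^{-1}t_2$ keeps the group and lowers the total separation. This proves the claim.

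Form a complex $W$ from $\hull(O)/H_A$ by identifying, for each tube, the image of each cell of $F$ with the image of the corresponding cell of $F'$. Consider a non-backtracking chain of identified vertices whose intermediate members are bare. A bare vertex lies in only one marked flat. By the claim, the chain enters and leaves that flat on opposite sides. So the intervals $I(\cdot)$ met along the chain, carried to a single flat, are disjoint and occur in order. In particular, at most one vertex of the chain is not bare.

It follows that each vertex of $W$ has at most one preimage that is not bare. Its link is the link of that preimage, or a 4-cycle if all preimages are bare. So $W\to X$ is a local isometry, and its lift $\Gamma\cdot\hull(O)$ is convex. By Lemma \ref{Near}, (W3) holds with $\bar J=\Gamma$.

Finally, apply this with $J=G$. The convex subcomplex $\Gamma\cdot\hull(O)$ is then all of $\X$, so every link in $W$ is $Q$. If there were a tube, a vertex strictly between its two intervals would have only bare preimages, and its link would be a 4-cycle. So there are no tubes, and $H_A=G$. By Lemma \ref{Fibers} every region is marked, and $\wt(G)\ge s(A)=s(D)$.
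\end{proof}

\section{Free factors of a generating set}\label{Factors}

In this section we prove Proposition \ref{Nielsen}. We first introduce a measure of how much of a subgroup is carried by long unbranched arcs in the two trees.

A \textit{frame} is a pair $(K,\Omega)$, where $K\le G$ and $\Omega$ is the union of the $K$-translates of the vertex sets of finitely many convex subcomplexes. These subcomplexes may be single vertices, and $\Omega$ is non-empty. Let $S_i(\Omega)$ be the subtree spanned by $\pi_i\Omega$. Its \textit{nodes} are the points of $\pi_i\Omega$ and its vertices of valence at least three. A \textit{neck} is a segment of $S_i(\Omega)$ with no node in its interior. A heavy neck lies in a unique maximal neck, whose stabilizer is trivial by Lemma \ref{Heavy}. A \textit{packing} is a set of heavy necks in the two trees such that no $K$-translate of one shares an edge with another. Let $\nu(\Omega)$ be the largest size of a packing. It is finite, since heavy necks use only finitely many orbits of edges.

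The \textit{join} of frames $(K_1,\Omega_1)$ and $(K_2,\Omega_2)$ has group $K=\langle K_1,K_2\rangle$ and set $K\Omega_1\cup K\Omega_2$. The \textit{join} of $(K_1,\Omega_1)$ and an element $t$ has group $K=\langle K_1,t\rangle$ and set $K\Omega_1$; in this case we put $\Omega_2=t\Omega_1$. In both cases, $\Sigma$ denotes the sum of $\nu$ over the one or two given frames. The \textit{gap} is the larger of the lengths of the two arcs from $S_i(\Omega_1)$ to $S_i(\Omega_2)$, $i=1,2$. The length is taken to be zero when the subtrees meet.

\begin{lemma}\label{Add}
\begin{enumerate}
\item If a vertex $x$ is at $\rho$-distance $d$ from $\hull(\Omega)$, then $\nu(\Omega)-2\le\nu(\Omega\cup Kx)\le\nu(\Omega)+d$.
\item If $\Omega_1\cap\Omega_2\ne\emptyset$, then the join has $\nu\le\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $a_i$ be the point of $S_i(\Omega)$ nearest $\pi_ix$. The only new nodes on $S_i(\Omega)$ are translates of $a_i$, and they spoil at most one member of a packing. Conversely, each new neck is an old neck or lies in a translate of $[a_i,\pi_ix]$.

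(2) Each tree of the join is a union of translates of the given trees. Such a translate is spanned by nodes. So if it shares an edge with a neck of the join, it contains that neck as one of its own necks. Thus a packing of the join gives packings of the given frames.
\end{proof}

\begin{lemma}\label{Gap}
If a join has gap $\ell\ge9$, then its group is the free product $K_1*K_2$, respectively $K_1*\langle t\rangle$, and it has $\nu\ge\Sigma+\ell/9-9$.
\end{lemma}

\begin{proof}
Say the gap is attained by the arc $\sigma$ from $S=S_1(\Omega_1)$ to $S'=S_1(\Omega_2)$. Put $m=\lfloor\ell/3\rfloor$. Let $\alpha$ and $\alpha'$ be the shortest initial and terminal segments of $\sigma$ of length $m$. The segment $\sigma_0$ between them has length at least $m$. In the case of an element $t$, assume for now that $t^{-1}\alpha'$ is not a $K_1$-translate of $\alpha$.

Consider the subtrees $S\cup K_1\alpha$ and $S'\cup K_2\alpha'$, or in the second case the single subtree $S\cup K_1\alpha\cup K_1t^{-1}\alpha'$. The far ends of the added arcs are distinct leaves, with trivial stabilizers by Lemma \ref{Heavy}. Connect copies of these subtrees by copies of $\sigma_0$, in the pattern of the Bass--Serre tree of the abstract free product. The resulting tree maps to $T_1$ locally injectively, so it embeds. Hence $K$ is the free product, and $\sigma_0$ is a neck of the join.

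Let $U$ be the set of vertices separated from $\Omega_1$ by every hyperplane of $\alpha$. The nearest point projection of $\pi_1U$ to $S_1(\Omega_1)$ is a point. Every edge in the projection of $\pi_2U$ to $S_2(\Omega_1)$ is a hyperplane crossing all of $\alpha$, so this projection is a light segment by Lemma \ref{Heavy}. A light segment that meets the interior of a heavy neck has an endpoint there. So the $K_1$-translates of each projection meet the interiors of at most two members of a packing of $\Omega_1$. Start with largest packings of the given frames, discard these members, and do the same at the other end of $\sigma$. At most eight members are lost.

The sets at all other vertices of the Bass--Serre tree lie in $K_1$-translates of $U$, or, in the second case, of the analogous set for $t^{-1}\alpha'$. So each surviving member for $\Omega_1$ is still a neck, and shares no edge with the trees of those sets. The same holds for $\Omega_2$. Adding $m$ heavy subsegments of $\sigma_0$ gives a packing of the join, and $\nu\ge\Sigma+m-8$.

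It remains to treat the case $t^{-1}\alpha'=g\alpha$ with $g\in K_1$. Replace $t$ by $tg$. Then $\sigma=[v,tv]$ for some vertex $v$, and both $[v,tv]$ and $[v,t^{-1}v]$ begin with $\alpha$. So the arc from $S$ to any minimal $\langle t\rangle$-invariant subtree contains $\alpha$. The hull of the join is $t$-invariant, so it contains a vertex $x$ projecting into such a subtree. The frames $(K_1,\Omega_1)$ and $(\langle t\rangle,\langle t\rangle x)$ have gap at least $m\ge3$. By the argument above, $K=K_1*\langle t\rangle$ and $\nu(K\Omega_1\cup Kx)\ge\Sigma+\lfloor m/3\rfloor-8$. By Lemma \ref{Add}(1), the same bound holds for $K\Omega_1$.
\end{proof}

A \textit{core} of a non-trivial finitely generated subgroup $K$ is a $K$-invariant convex subcomplex whose two projections are minimal invariant subtrees. To find one, take the preimage of a minimal subtree of $T_1$, and inside it the preimage of a minimal subtree of its image in $T_2$. We will use the following observation.
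\begin{equation}\label{Core}
\begin{gathered}
\text{Each vertex of a core of $K$ is at $\rho$-distance $0$}\\
\text{from every $K$-invariant convex subcomplex.}
\end{gathered}
\end{equation}
Indeed, a minimal subtree lies in any invariant subtree that it meets. If they are disjoint, the arc between them is fixed by $K$. That arc is then light by Lemma \ref{Heavy}, and the minimal subtree is one of its ends.

Now fix $H\ne1$, and suppose the least number $k$ of elements that generate $G$ together with $H$ is positive. Choose such elements, and let $\phi\colon\mathbb F=H*F_k\to G$ be the resulting surjection, where $F_k$ is free of rank $k$.

A \textit{factor} is a non-trivial subgroup $K$ with $\mathbb F=K*K'$, such that either $H\le K$, or $K'$ contains a conjugate of $H$. In the first case $K$ is \textit{anchored}. By the Kurosh subgroup theorem, an anchored factor has the form $H*F_j$ with $K'\cong F_{k-j}$. An unanchored factor is a free group $F_j$, with $K'$ conjugate to a subgroup $H*F_{k-j}$. Put $n(K)=2j$ in the first case and $n(K)=2j-1$ in the second. Since $k$ is least, $\phi K\neq1$ for every factor.

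Choose for each factor a \textit{standard frame} with group $\phi K$. If $K$ is anchored, its set is the orbit of the vertex set of $\hull(Ho)$. Otherwise it is the orbit of one vertex of a core of $\phi K$. Write $\nu(K)$ for its value of $\nu$.

Suppose $\Omega$ is another frame for $\phi K$. Assume it consists of $m$ orbits of vertices, together with the standard set if $K$ is anchored. Add the standard set to $\Omega$, and then remove the $m$ orbits. By \eqref{Core} and Lemma \ref{Add}(1),
\begin{equation}\label{Forget}
\nu(K)\le\nu(\Omega)+2m.
\end{equation}

A \textit{splitting} of a factor $K$ is a decomposition $K=K_1*K_2$ with \textit{vertex groups} $K_1$ and $K_2$, or a decomposition $K=K_1*\langle t\rangle$ with $t\neq 1$ and the single vertex group $K_1$. We require the vertex groups to be non-trivial, and $H\le K_1$ if $K$ is anchored. The vertex groups are factors, and their values of $n$ add up to less than $n(K)$. The gap $\ell$ and the sum $\Sigma$ of a splitting are those of the join of the standard frames, using $\phi(t)$ in the second case. This join has $\nu\le\nu(K)+2$, as one sees by adding its orbits to the standard frame of $K$ and then removing at most one orbit. So Lemma \ref{Gap} gives
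\begin{equation}\label{Gain}
\nu(K)\ge\Sigma+\ell/18\qquad\text{if }\ell\ge200.
\end{equation}

Define $\cost(K)$ to be the least $N$ with the following property. For every subgroup $J$ with $H\le J\le G$, there is $g\in G$, with $g=1$ if $K$ is anchored, such that
\[
\wt\langle J,\,g(\phi K)g^{-1}\rangle\le\wt(J)+N.
\]
Thus $\cost(H)=0$. The constants $c_1,c_2$ below are universal.

\begin{lemma}\label{Cost}
An unanchored cyclic factor has $\cost(K)\le c_1(\nu(K)+1)$. If $K$ has a splitting with gap $\ell$, then $\cost(K)$ exceeds the total cost of the vertex groups by at most $c_1(\ell+1)$.
\end{lemma}

\begin{proof}
If $\phi K=\langle t\rangle$ and its standard set is the orbit of $x$, then $\nu(K)=\rho(x,tx)$. Translate $x$ to $o$ or $o'$ and apply (W2).

For the second statement, enlarge $J$ to contain $g_i(\phi K_i)g_i^{-1}$ for each vertex group, paying their costs. Then pass to the group $\bar J$ of (W3). If there is only one vertex group, put $g_2=g_1\phi(t)^{-1}$. Choose vertices $x_i\in\hull(\Omega_i)$ with $\rho(x_1,x_2)\le2\ell$. Each $g_ix_i$ is at $\rho$-distance $0$ from $\hull(\bar Jo)$. This follows from \eqref{Core} for an unanchored vertex group, and is immediate for an anchored one. So $g_ix_i$ is a bounded distance from $h_io$ for some $h_i\in\bar J$.

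The element $h_1^{-1}g_1g_2^{-1}h_2$ therefore moves $o$ by at most $2\ell+O(1)$. Adjoin it to $\bar J$, using (W2). The resulting group contains $g_1g_2^{-1}$, and hence contains $g_1(\phi K)g_1^{-1}$.
\end{proof}

Define \textit{good} factors recursively. The factor $H$ and the unanchored cyclic factors are good. So is any factor that has a splitting with good vertex groups and gap at least $200$.

\begin{lemma}\label{Good}
Let $K$ be good. Then $\phi$ is injective on $K$, and $\cost(K)\le18c_1(\nu(K)+n(K))$. Each tree of its standard frame has at most $3n(K)$ orbits of heavy maximal necks.
\end{lemma}

\begin{proof}
The first two statements follow by induction from Lemmas \ref{Gap} and \ref{Cost} and from \eqref{Gain}.

For the last, collapse each component of the complement of the open heavy maximal necks. This presents $K$ as a finite graph of groups with trivial edge groups. Exactly one vertex of the graph receives the standard set. Let $V_1$ count this vertex and all others with non-trivial group. Let $V_0$ count the remaining vertices, each of which has valence at least three. Let the graph have $E$ edges and first Betti number $b$. Write $K=F_j$ or $H*F_j$. Grushko's theorem, applied after killing $H$ in the second case, gives $V_1-1+b\le j$. Since $E=V_0+V_1-1+b$ and $3V_0\le2E$, we get $E\le3j\le3n(K)$.
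\end{proof}

The factor $\mathbb F$ itself is not good. Every vertex of $T_i$ lies in $\pi_i(Go)$, so $\nu(\mathbb F)=0$, whereas \eqref{Gain} would make it positive.

\begin{lemma}\label{Bad}
Let $K$ have least $n(K)$ among the factors that are not good. Then $\cost(K)\le c_2\,n(K)$.
\end{lemma}

\begin{proof}
The factor $K$ has splittings. Each has good vertex groups, and hence gap less than $200$. Choose one with $\Sigma$ least. We claim that all necks in the standard frames of its vertex groups have length at most $12000$. Given this, Lemma \ref{Good} bounds $\Sigma$, and then the costs of the vertex groups, by a constant times $n(K)$. Lemma \ref{Cost} then completes the proof.

Suppose a vertex group $M$ has a longer maximal neck. We identify $M$ with $\phi M$. Choose a vertex $q\in\hull(\Omega_2)$ within $\rho$-distance $400$ of $\hull(\Omega_1)$. If there are two vertex groups, add the orbit of $q$ to both frames. If there is one, add the orbits of $q$ and $\phi(t)^{-1}q$ to its frame. By Lemma \ref{Add}(1), this raises $\Sigma$ by at most $400$.

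The long neck has trivial stabilizer, so it acquires at most two interior nodes. It therefore contains a maximal neck $\beta$ of the enlarged frame with $|\beta|\ge3999$. Add to the frame of $M$ the orbits of two vertices of its hull that lie over the ends of $\beta$. This does not raise $\nu$.

Remove the interiors of the $M$-translates of $\beta$ from the tree. Each of the two components adjacent to $\beta$ gives a frame, consisting of its stabilizer and the points of the set that project into it. Accordingly $M=M'*M''$, or $M=M'*\langle u\rangle$ if the two components are translates of each other. The frame of $M$ is the corresponding join, with gap at least $|\beta|$. By Lemma \ref{Gap}, replacing it by its pieces lowers the total $\nu$ by at least $3999/9-9>435$.

In the case $M=M'*M''$, both groups are non-trivial. For if one component had trivial stabilizer, we could delete its translates and those of $\beta$ from the standard tree, leaving a smaller invariant subtree. This is impossible if the standard tree is minimal. It is also impossible in the anchored case, since the deleted components would contain no translate of the projection of $\hull(Ho)$.

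Now refine the splitting of $K$ by this decomposition of $M$. Attach the ends of the old edge to the pieces containing $q$ and, where relevant, $\phi(t)^{-1}q$. Then collapse the old edge. This gives a decomposition of $K$ with one edge. Its vertex groups are non-trivial, since in the case $M=M'*\langle u\rangle$ the group $M'$ is enlarged by the collapse. If $K$ is anchored, a conjugate of $H$ lies in a vertex group, because no translate of $\beta$ separates the projection of $\hull(Ho)$. So after conjugation we have a new splitting of $K$.

Collapsing the old edge amounts to joining frames whose sets share the point $q$. By Lemma \ref{Add}(2), this does not raise the total $\nu$. Apart from the anchored set, the resulting frames contain at most six orbits in all. By \eqref{Forget}, the new splitting has sum at most $\Sigma+400-435+12$. This contradicts the choice of $\Sigma$.
\end{proof}

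\begin{proof}[Proof of Proposition \ref{Nielsen}]
We show that $\wt(G)\le\wt(H)+3c_2k$ by induction on $k$, which we may take to be least for $H$. The case $k=0$ is trivial. Otherwise take $K$ as in Lemma \ref{Bad}.

If $K=H*F_j$ is anchored, then $j\ge1$. The group $H'=\phi K$ has weight at most $\wt(H)+2c_2j$, and it generates $G$ together with $k-j$ elements.

If $K=F_j$ is unanchored, then $j\ge2$. Some group $H'=\langle H,g(\phi K)g^{-1}\rangle$ has weight at most
\[
\wt(H)+c_2(2j-1)\le\wt(H)+3c_2(j-1).
\]
It generates $G$ together with one conjugating element and $k-j$ others.

In both cases, the inductive hypothesis applied to $H'$ gives the result.
\end{proof}

\section{Weaving braids}\label{Braids}

For $p\ge3$ and $q\ge2$, the \textit{weaving link} $W(p,q)$, also called a Turk's head link, is the closure of the alternating $p$-braid $(\sigma_1\sigma_2^{-1}\sigma_3\cdots\sigma_{p-1}^{\pm1})^q$. It is prime and non-split \cite{DS}. These links show how the seed number can be estimated by hand.

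\begin{corollary}
The rank of the group, the tunnel number and the bridge number of $W(p,q)$ all lie between two universal positive multiples of $\min(p,q)$.
\end{corollary}

\begin{proof}
Let $D$ be the closed braid diagram. The $p+1$ regions met by a ray from the braid axis are a set of seeds. So are the region containing the axis and its $q$ neighbors. Hence $s(D)\le\min(p,q)+1$.

For a lower bound, select the $2s(D)-4$ underived edges from the proof of Theorem \ref{Main}. Visit the crossings one at a time, each time choosing a crossing with two adjacent selected edges and then selecting all four of its edges. By that proof, every crossing is eventually visited. The number of ends of selected edges at unvisited crossings never increases. So at every stage, at most $4s(D)-8$ edges join visited crossings to unvisited ones.

The 4-valent graph $D$ contains an $m\times m$ square grid, running diagonally, with $m=\min(\lfloor p/2\rfloor,q)$. We may assume $m\ge2$. Stop just before the first time a row or column of this grid is completely visited; say it is a row. That row and $m-1$ of the columns each contain both visited and unvisited crossings. So $m\le4s(D)-8$, and Theorem \ref{Main} applies.
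\end{proof}

\end{document}
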